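# Exact Minimax Estimation of Monotone, Convex and Bounded Variation Functions using Shrinkage Priors on Differences

Claude

*Autonomous unpublished manuscript*

**Abstract**

Monotone, convex, Lipschitz and bounded variation functions are defined by the sign or the size of a derivative. Their minimax rates under squared error loss are classical, but a sharp result like Pinsker's theorem for Sobolev ellipsoids has been missing. We prove such a theorem for every $L_p$ ball of $k$-th derivatives, $1\le p\le\infty$, with or without a sign constraint. The normalized minimax risk converges, and we identify its limit by a variational formula. A single posterior mean, built from horseshoe priors on differences, attains this limit without knowledge of $p$, the radius or the sign constraint. It is also super-efficient at every fixed function in these classes.

**Key words**: Dirichlet process; Horseshoe prior; Isotonic regression; Pinsker constant; Total variation.

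## 1 Introduction

A nonparametric estimator is called asymptotically minimax if the ratio of its maximum risk to the minimax risk tends to one. For Sobolev ellipsoids, Pinsker (1980) found the exact asymptotic risk under squared error loss. Efromovich and Pinsker (1984) attained it adaptively, and Nussbaum (1985) carried it over to regression. The same questions arise for the classes behind isotonic regression, convex regression and total variation denoising.

The rates for these classes are well understood. See Nemirovski (2000) for $L_p$ balls of derivatives, Mammen and van de Geer (1997) and Tibshirani (2014) for total variation, and Zhang (2002) and Bellec (2018) for shape constraints. Shang (2026) determines the order of the isotonic least squares risk at each signal. All of these bounds leave a constant factor open. Beyond ellipsoids, exact results are available for supremum norm loss (Korostelev, 1993) and for Besov bodies (Donoho and Johnstone, 1998; Zhang, 2005). A Besov body constrains only the absolute values of wavelet coefficients, so its analysis reduces to scalar problems. Monotonicity and bounded variation are not of this form, and Donoho and Johnstone treat the latter by enclosing it between two Besov bodies. To our knowledge, neither the exact asymptotic risk nor an explicit estimator attaining it has been found for monotone, convex, Lipschitz or bounded variation functions.

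Our use of horseshoe priors follows Okano, Hamura, Irie and Sugasawa (2022), who build on Faulkner and Minin (2018). They describe a monotone function by its differences and give these independent half-horseshoe priors. The constraint then holds automatically, the spike of the prior handles flat stretches, and its tail accommodates jumps. For our lower bound, we draw independent blocks of differences and sum them. For the upper bound, we put horseshoe priors on orthonormal differences and let a Dirichlet process learn their joint law within a block.

We obtain three results. First, the normalized minimax risk converges to the largest Bayes risk per unit length that a moment constraint on the derivative allows. Second, one posterior mean attains this constant on all classes of a given order. Third, its risk at any fixed function is of smaller order than the minimax risk. As in Donoho and Johnstone (1998), the constant is given by a variational problem. We do not obtain a closed form outside Pinsker's case.

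Section 2 defines the classes and the prior, Section 3 states the results, and Section 4 discusses their limits. All proofs are in the Appendix.

## 2 Methods

### 2.1 Model formulation

We observe
$$dY(t)=f(t)\,dt+n^{-1/2}\,dW(t),\qquad 0\le t\le1,$$
where $W$ is a Brownian motion. Fix an integer $k\ge1$ and $p\in[1,\infty]$, and put $\beta=1/(2k+1)$. For a function on an interval $I$, let
$$[f]_{p,I}=\Big(|I|^{-1}\int_I|f^{(k)}|^p\Big)^{1/p},$$
with the essential supremum when $p=\infty$. The derivative is distributional and is taken on the interior of $I$. For $p=1$ it may be a signed measure, and the integral is then its total variation. This quantity is nondecreasing in $p$. We omit $I$ when it is the whole domain.

The *two-sided* class is $\{f:[f]_p\le V\}$, and the *one-sided* class also requires $f^{(k)}\ge0$. We write $\mathcal F(V)$ for either class, with $V>0$ fixed. The main examples are the following.

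- The one-sided classes with $p=1$ consist of nondecreasing functions with range at most $V$ ($k=1$) and convex functions whose slope increases by at most $V$ ($k=2$).
- The two-sided classes with $p=1$ are the total variation classes of trend filtering.
- The two-sided classes with $p=2$ and $p=\infty$ are the Sobolev and Lipschitz-type classes.

The minimax risk is
$$R_n(V)=\inf_{\tilde f}\sup_{f\in\mathcal F(V)}E\|\tilde f-f\|^2 .$$
Here and below, $\|\cdot\|$ is the $L_2$ or Euclidean norm.

### 2.2 Orthonormal differences

Differences of consecutive observations are correlated, which Okano et al. (2022) identify as the difficulty in their robustness analysis. We avoid it by using the basis of Alpert (1993).

Let $\mathcal P$ denote the polynomials of degree less than $k$. Consider the functions on $[0,1]$ that belong to $\mathcal P$ on each half and are orthogonal to $\mathcal P$, and fix an orthonormal basis $\psi_1,\dots,\psi_k$ of this space. Translation and dilation give unit vectors $\psi_{I,a}$ on every dyadic interval $I$. We say that $I$ has *level* $j$ if $|I|=2^{-j}$. Define
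$$\eta_{I,a}=\sqrt n\int\psi_{I,a}f,\qquad z_{I,a}=\sqrt n\int\psi_{I,a}\,dY\sim\mathcal N(\eta_{I,a},1).$$
We call the $\eta_{I,a}$ *differences*. For $k=1$ we take $\psi_1=1_{[1/2,1]}-1_{[0,1/2)}$. Then $\eta_{I,1}$ is a positive multiple of the difference of two adjacent averages, so it is nonnegative when $f$ is nondecreasing.

Let $Tf\in\mathcal P$ be the Taylor polynomial of $f$ at either endpoint of $I$, formed from one-sided limits. Taylor's formula gives $|f-Tf|\le|I|^k[f]_{1,I}$ on $I$, and hence
$$\Big|\int\psi_{I,a}f\Big|\le\|f-Tf\|_{L_2(I)}\le|I|^{k+1/2}[f]_{1,I}.\tag{1}$$

### 2.3 Priors for differences

Let $\pi_\tau$ be the horseshoe density with scale $\tau$, which is the density of $\tau$ times the product of independent standard normal and half-Cauchy variables. The half-horseshoe density is $2\pi_\tau$ on $[0,\infty)$. Theorem 1 of Carvalho, Polson and Scott (2010) bounds $\pi_1(u)$ below and above by constant multiples of $\log(1+4/u^2)$ and $\log(1+2/u^2)$. So for $0<\tau\le1$, both densities satisfy
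$$c\,\tau(1+|u|)^{-2}\le\pi_\tau(u)\le C\tau^{1/2}|u|^{-3/2}\tag{2}$$
on their supports.

For large $n$, put
$$j_0=\lfloor\beta\log_2n\rfloor,\qquad J=\lceil(\log\log n)^{1/2}\rceil,\qquad N=2^{j_0-J},\qquad d=k(4^J-1).$$
The $N$ intervals of level $j_0-J$ are called *blocks*. A function in $L_2[0,1]$ splits into three orthogonal parts, to which we assign independent priors.

- *Polynomial part.* The projection onto $\mathcal P$ in each block has a flat prior.
- *Central differences.* Collect the differences of levels $j_0-J,\dots,j_0+J-1$ in block $b$ into a vector $\eta_b\in\mathbb R^d$, in the same order for all blocks. Define $z_b$ likewise. Given $G$, the $\eta_b$ are independent with law $G$. The law $G$ follows the Dirichlet process (Ferguson, 1973) with base measure $H=\pi_1^{\otimes d}$, of total mass one.
- *Fine differences.* For $i\ge J$, the differences of level $j_0+i$ are independent with density $\pi_{\tau_i}$, where $\tau_i=2^{-12i}$.

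Our estimator $\hat f$ is the coefficientwise posterior mean. It depends on the class only through $k$.

For the one-sided classes with $k=1$, the half-horseshoe may replace the horseshoe throughout, and our proofs cover both choices. If the estimate itself must be monotone or convex, it can be projected onto that cone without increasing the loss.

## 3 Theoretical properties

### 3.1 Exact minimax risk

Let $U$ be a random vector or function with finitely many values, and let $\xi$ be independent standard Gaussian white noise. We write $\operatorname{mmse}_t(U)$ for the smallest mean squared error in estimating $U$ from $\sqrt t\,U+\xi$. We write $\operatorname{mmse}_t(U\mid S)$ when a further variable $S$ is observed, and we omit $t$ when $t=1$.

Call a random function $g$ on $[0,L]$ *feasible* if it has finitely many values, is orthogonal to $\mathcal P$, and satisfies $E[g]_p^p\le1$. For $p=\infty$, the last condition means $[g]_\infty\le1$ surely. In the one-sided case we also require $g^{(k)}\ge0$. Define
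$$B(L)=\sup\{\operatorname{mmse}(g):g\text{ is feasible on }[0,L]\}.$$

**Theorem 1.** *For every class in Section 2.1, the limit $C_*=\lim_{L\to\infty}B(L)/L$ exists and lies in $(0,\infty)$, and*
$$R_n(V)=\{C_*+o(1)\}\,V^{2/(2k+1)}\,n^{-2k/(2k+1)}.$$
*Moreover, there is a constant $C$ depending only on $k$ such that, for all $L\ge2$,*
$$\frac{B(L)}L-C\Big(\frac{\log L}L\Big)^{1/2}\le C_*\le\frac{B(L)+k}L .$$

For the two-sided class with $p=2$, $C_*$ is Pinsker's constant $(2k+1)^\beta\{k/(\pi(k+1))\}^{2k\beta}$. In general, the second display approximates $C_*$ by a concave maximization over priors on a fixed interval.

Relaxing a ball to a moment constraint is the minimax Bayes method of Pinsker (1980) and Donoho and Johnstone (1998). The new difficulty is that blocks cannot be chosen independently, because the function must continue from one block to the next. We make only the differences independent. We then show that the resulting dependence reveals $O(\log L)$ nats per block, which is too little to affect a risk of order $L$.

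### 3.2 Efficiency of the posterior mean

**Theorem 2.** *Fix $k$. For every $p\in[1,\infty]$, every $V>0$, and both the one-sided and two-sided classes,*
$$\sup_{f\in\mathcal F(V)}E\|\hat f-f\|^2=\{1+o(1)\}R_n(V).$$

For $k=1$, the same estimator is thus asymptotically minimax for monotone, bounded variation, Sobolev and Lipschitz functions. The main ingredient is that it performs as well as the Bayes rule for the unknown empirical law of the blocks.

**Proposition 1.** *There is a sequence $\varepsilon_N\to0$ with the following property. Let $d\le(\log N)^{1/4}$, and let $\eta_1,\dots,\eta_N$ be fixed points in the support of $H$ with $N^{-1}\sum_b\|\eta_b\|\le\log N$. Let $z_b\sim\mathcal N(\eta_b,I_d)$ be independent, and let $\hat\eta_b$ be the posterior means under the Dirichlet process prior above. If $U$ is drawn uniformly from the list $\eta_1,\dots,\eta_N$, then*
$$\frac1N\sum_bE\|\hat\eta_b-\eta_b\|^2\le\operatorname{mmse}(U)+\varepsilon_N .$$

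This is a compound decision result in the sense of Robbins (1951). The closest Bayesian results are those of Datta (1991) and Ignatiadis and Kankanala (2026). Jiang and Zhang (2009) and Saha and Guntuboyina (2020) treat maximum likelihood. We need a growing dimension and can assume only a first moment, since one jump of $f$ makes one $\eta_b$ very large. The polynomial tail in (2) keeps the cost of such a block logarithmic.

### 3.3 Super-efficiency

**Theorem 3.** *For every fixed $f\in\mathcal F(V)$, we have $E\|\hat f-f\|^2=o(n^{-2k/(2k+1)})$.*

In particular, every bounded monotone function is estimated with risk $o(n^{-2/3})$. By contrast, isotonic least squares has risk of exact order $n^{-2/3}$ when the slope is bounded away from zero and infinity (Chatterjee, 2014). Super-efficiency throughout a Sobolev class was established by Brown, Low and Zhao (1997).

### 3.4 Extensions

**Corollary 1.**

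*(a) Theorem 2 also holds for a plug-in estimator that is computed from $O(n)$ coefficients by $O(n)$ elementary operations and scalar posterior means.*

*(b) There is one randomized estimator that satisfies Theorem 2 for all $k$ simultaneously.*

*(c) Let $y_i\sim\mathcal N(\theta_i,1)$, $i=1,\dots,n$, be independent, with loss $n^{-1}\|\tilde\theta-\theta\|^2$. The minimax risk over $\{\sum_i|\theta_i-\theta_{i-1}|\le V\}$, or over its nondecreasing elements, is $\{C_*+o(1)\}(V/n)^{2/3}$. Here $C_*$ is the corresponding constant for $k=p=1$, and it is attained without knowledge of $V$.*

## 4 Concluding remarks

We have extended Pinsker's theorem and its adaptive version from ellipsoids to classes defined by the sign and the $L_p$ size of a derivative. Priors on differences supply both the lower bound and an estimator that matches it.

The results are asymptotic and assume a known noise level. The remainder terms in our proofs decay very slowly, so they do not establish a gain at practical sample sizes. The numerical value of $C_*$ outside Pinsker's case, the form of the least favorable priors, and the extension to several covariates remain open.

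## Appendix

Throughout, $c$ and $C$ are positive constants that depend at most on $k$. We write $\phi$ for the standard normal density in the relevant dimension and $\mathcal I$ for mutual information in nats. For a law $G$, the marginal density is $m_G=\phi*G$ and the posterior mean is $\delta_G(z)=z+\nabla m_G(z)/m_G(z)$.

### A1 Preliminary lemmas

The first inequality below appears in Jiang and Zhang (2009) for dimension one.

**Lemma 1.** *We have $\|\delta_G(z)-z\|^2\le2\log\{\phi(0)/m_G(z)\}$. In particular, if $G$ gives mass at least $w$ to the closed unit ball about $\eta$, then*
$$\|\delta_G(z)-z\|^2\le2\log(1/w)+(\|z-\eta\|+1)^2 .$$

*Proof.* The posterior mean of $u\mapsto\exp(\|u-z\|^2/2)$ equals $\phi(0)/m_G(z)$. Jensen's inequality gives the first claim. The second follows from $m_G(z)\ge w\,\phi(0)\exp\{-(\|z-\eta\|+1)^2/2\}$. ∎

The next lemma quantifies the effects of the spike and the tail. Sharper bounds for the two-sided horseshoe are given by van der Pas, Kleijn and van der Vaart (2014).

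**Lemma 2.** *Let $\delta$ be the posterior mean under the horseshoe or half-horseshoe prior with scale $\tau\le1$. If $\eta$ lies in the support of the prior and $z\sim\mathcal N(\eta,1)$, then*
$$E\{\delta(z)-\eta\}^2\le C\{\tau^{1/6}+|\eta|\log(e/\tau)\}.$$

*Proof.* Put $\Lambda=\log(e/\tau)$ and $\xi=z-\eta$. By (2), the interval $[\eta,\eta+1]$ has prior mass at least $c\tau(2+|\eta|)^{-2}$. Lemma 1 gives
$$\{\delta(z)-\eta\}^2\le C\{\Lambda+\log(2+|\eta|)+\xi^2\},\tag{3}$$
which proves the claim for $|\eta|\ge1$.

Now let $|\eta|<1$. By (2), $\int|u|\pi_\tau(u)\phi(z-u)\,du\le C\tau^{1/2}$. The prior mass of $[0,1]$ is at least $c$, so the marginal density is at least $c\,\phi(|z|+1)$. Hence
$$\delta(z)^2\le C\tau e^{(|\xi|+2)^2}\le C\tau e^{5\xi^2/4}.$$
On $\{\xi^2\le2\Lambda/3\}$, the loss is therefore at most $C\tau^{1/6}+2|\eta|$. On the complement, (3) bounds it by $C\xi^2\le Ce^{-\Lambda/6}\xi^2e^{\xi^2/4}$, whose expectation is at most $C\tau^{1/6}$. ∎

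We use the identity of Guo, Shamai and Verdú (2005): if $U$ has finitely many values, then
$$\mathcal I(U;\sqrt t\,U+\xi)=\frac12\int_0^t\operatorname{mmse}_u(U)\,du.\tag{4}$$
It applies to random functions by projecting onto the span of their values. Part (a) below is a standard use of this identity.

**Lemma 3.** *Let $U$ have finitely many values.*

*(a) If $(U,S)$ is independent of $\xi$ and $0<s<t$, then*
$$\operatorname{mmse}_t(U)\le\operatorname{mmse}_s(U\mid S)+\frac{2\,\mathcal I(U;S)}{t-s}.$$

*(b) If $U$ is scalar, then $\operatorname{mmse}(U)$ and $\mathcal I(U;U+\xi)$ are at most $C(E|U|)^{3/4}$.*

*Proof.* (a) Put $Z=\sqrt t\,U+\xi$. The chain rule gives $\mathcal I(U;Z)\le\mathcal I(U;S)+\mathcal I(U;Z\mid S)$. Applying (4) with and without conditioning, we obtain
$$\int_0^t\{\operatorname{mmse}_u(U)-\operatorname{mmse}_u(U\mid S)\}\,du\le2\,\mathcal I(U;S).$$
The integrand is nonnegative. Both of its terms are nonincreasing in $u$, so on $[s,t]$ it is at least $\operatorname{mmse}_t(U)-\operatorname{mmse}_s(U\mid S)$.

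(b) Put $a=E|U|$. If $a\ge1$, use $\operatorname{mmse}(U)\le1$. If $0<a<1$, apply Lemma 2 to the horseshoe with $\tau=a^6$. This proves the first bound. The second follows from (4), since $\operatorname{mmse}_u(U)=u^{-1}\operatorname{mmse}(\sqrt u\,U)\le Ca^{3/4}u^{-5/8}$. ∎

### A2 Proof of Proposition 1

Put $\ell=\log N$. All inequalities below hold once $N$ exceeds an absolute constant. Let $m$ and $\delta$ be the marginal density and posterior mean for the law of $U$.

Let $\bar G_b=E[G\mid(z_i)_{i\ne b}]$ and $m_b=m_{\bar G_b}$. Bayes' formula gives the leave-one-out representation $\hat\eta_b=\delta_{\bar G_b}(z_b)$, as in Datta (1991). Conjugacy of the Dirichlet process gives $\bar G_b\ge H/N$.

**Step 1: Prior mass.** Put $r=\lceil N^{1/(4d)}\rceil\ge\exp(\ell^{3/4}/4)$. Partition $\mathbb R^d$ into cubes whose sides have the form $[j/r,(j+1)/r)$. Their diameter is $\kappa=\sqrt d/r\le1$. Let $\mathcal Q$ be the set of cubes containing some $\eta_i$.

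At most $N\ell/r$ of the $\eta_i$ have norm at least $r$. Hence
$$|\mathcal Q|\le(2r^2)^d+N\ell/r\le8^dN^{1/2}+N\ell/r\le2N\ell/r .$$
Each $\eta_i$ has norm at most $N\ell$, and each cube in $\mathcal Q$ lies in the support of $H$. So (2) gives
$$H(Q)/N\ge N^{-4d}\qquad(Q\in\mathcal Q).\tag{5}$$

**Step 2: Marginal likelihood.** Fix $b$ and put $M=N-1$. In Steps 2 and 3, the index $i$ runs over $i\ne b$. Let $G^\circ$ be the empirical law of these $\eta_i$, and let $m^\circ=m_{G^\circ}$. Writing $\Pi$ for the prior of $G$, define
$$\mathcal L=\int\prod_i\frac{m_G(z_i)}{m^\circ(z_i)}\,d\Pi(G).$$

Take cubes $Q_i\in\mathcal Q$, and let $n_Q$ count the occurrences of $Q$ among them. By the moments of the Dirichlet distribution, the prior probability that the $i$-th draw lies in $Q_i$ for every $i$ is
$$\frac1{M!}\prod_Q\prod_{j=0}^{n_Q-1}\{H(Q)+j\}\ \ge\ N^{-4d|\mathcal Q|}\,\frac{\prod_Qn_Q!}{M!}\ \ge\ N^{-4d|\mathcal Q|}\prod_iG^\circ(Q_i).$$
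The first inequality uses (5). The second holds because a multinomial probability is at most one.

If $u$ and $v$ lie in the same cube, then $\phi(z-v)\ge\phi(z-u)e^{-\kappa\|z-u\|-\kappa^2/2}$. Let $a(z)$ be the posterior mean of $u\mapsto\|z-u\|$ under $G^\circ$. Summing over $(Q_i)$ and applying Jensen's inequality gives
$$\log\mathcal L\ge-4d\ell|\mathcal Q|-\sum_i\{\kappa\,a(z_i)+\kappa^2/2\}.$$
The average of the densities of the $z_i$ is $m^\circ$. Therefore $\sum_iEa(z_i)=M\int a\,m^\circ\le M\sqrt d$, and
$$E\log\mathcal L\ge-M\zeta,\qquad\zeta=\ell^3/r.\tag{6}$$

**Step 3: Convergence of the predictive density.** Fix a measurable function $h$ with $|h|\le1$, and put
$$D(G)=M^{-1}\sum_ih(z_i)-\int h\,m_G .$$
For fixed $G$ and real $t$, we apply the inequality of arithmetic and geometric means, as in Zhang (2009), and then Hoeffding's lemma:
$$E\Big[e^{tMD(G)}\prod_i\frac{m_G(z_i)}{m^\circ(z_i)}\Big]\le\Big(\int m_G\,e^{t(h-\int hm_G)}\Big)^M\le e^{Mt^2/2}.$$
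Let $E_b$ denote posterior expectation given $(z_i)_{i\ne b}$. Adding the bounds for $t$ and $-t$ and integrating over $\Pi$ gives $E[\mathcal L\,E_be^{tM|D(G)|}]\le2e^{Mt^2/2}$ for $t>0$. Jensen's inequality and (6) yield
$$t\,EE_b|D(G)|\le\zeta+M^{-1}\log2+t^2/2 .$$
Take $t=\zeta^{1/2}$, and note that $\zeta\ge1/M$. We also have $E|M^{-1}\sum_ih(z_i)-\int hm^\circ|\le M^{-1/2}$ and $\int|m^\circ-m|\le2/N$. Since $m_b=E_bm_G$, it follows that
$$E\Big|\int h\,(m_b-m)\Big|\le C\zeta^{1/2}.$$

Apply this to sines and cosines. The Fourier transform of $m_b-m$ at $\omega$ then has expected modulus at most $C\zeta^{1/2}$. Its modulus is also at most $2e^{-\|\omega\|^2/2}$, so its expected modulus is at most $C\zeta^{1/4}e^{-\|\omega\|^2/4}$. Put $\Delta_b=\sup|m_b-m|+\sup\|\nabla(m_b-m)\|$. Fourier inversion gives
$$E\Delta_b\le\frac{C\zeta^{1/4}}{(2\pi)^d}\int(1+\|\omega\|)e^{-\|\omega\|^2/4}\,d\omega\le C\zeta^{1/4}\le C\ell\exp(-\ell^{3/4}/16).\tag{7}$$

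**Step 4: Conclusion.** Put $X_b=\|\hat\eta_b-\delta(z_b)\|$. Both $\bar G_b$ and the law of $U$ give mass at least $N^{-4d}$ to the cube containing $\eta_b$. Lemma 1 therefore gives $EX_b^4\le C\ell^4$.

Let $\lambda=\exp(-\ell^{2/3})$ and $\Omega_b=\{m(z_b)\ge\lambda,\ \Delta_b\le\lambda^2\}$. With all functions evaluated at $z_b$,
$$m_b\,(\hat\eta_b-\delta)=\nabla(m_b-m)+(m-m_b)(\delta-z_b).$$
On $\Omega_b$ we have $m_b\ge\lambda/2$, and Lemma 1 gives $\|\delta-z_b\|^2\le2\ell^{2/3}$. Thus $X_b\le\ell\lambda$ on $\Omega_b$.

Put $K=\exp(\ell^{1/4})$. Splitting the integral at $\|z\|=K$, we obtain
$$\frac1N\sum_bP\{m(z_b)<\lambda\}=\int_{m<\lambda}m\le\lambda(2K)^d+\frac{\ell+\sqrt d}K .$$
Together with (7) and Markov's inequality, this shows that $N^{-1}\sum_bP(\Omega_b^c)\le3\ell/K$. By the Cauchy–Schwarz inequality,
$$\frac1N\sum_bEX_b^2\le\gamma:=\ell^2\lambda^2+C\ell^3K^{-1/2}.$$
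Finally, $N^{-1}\sum_bE\|\delta(z_b)-\eta_b\|^2=\operatorname{mmse}(U)\le d\le\ell$. Minkowski's inequality proves the proposition with $\varepsilon_N=2(\ell\gamma)^{1/2}+\gamma\to0$. ∎

### A3 Proof of Theorems 1 and 2

**Step 1: Scaling.** Let $\rho(L)$ be the minimax risk on $[0,L]$ with unit noise and radius one. The map $g\mapsto a^{1/2}g(a\,\cdot)$ is an isometry from $L_2[0,L]$ onto $L_2[0,L/a]$, and it multiplies $[g]_p$ by $a^{k+1/2}$. So changing the radius from one to $v$ changes $\rho(L)$ and $B(L)$ into $\rho(Lv^{2\beta})$ and $B(Lv^{2\beta})$. In particular, both functions are nondecreasing, and
$$nR_n(V)=\rho\big((nV^2)^\beta\big).\tag{8}$$

**Step 2: Existence of $C_*$.** Let $g$ be feasible on $[0,1]$. It has $k2^j$ coefficients at level $j\ge0$. By (1), their expected absolute values average at most $2^{-3j/2}$. Estimating each coefficient separately and using Lemma 3(b) and Jensen's inequality, we get
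$$B(1)\le C\sum_{j\ge0}2^j2^{-9j/8}\le C .$$

Next let $g$ be feasible on $[0,ML]$, where $M$ is an integer. Choose one of the $M$ subintervals of length $L$ uniformly. Restrict $g$ to it, remove the projection onto $\mathcal P$, and translate to $[0,L]$. The resulting random function $\bar g$ is feasible.

On each subinterval, estimate the polynomial part by its observation and the rest by the Bayes rule for $\bar g$. This estimator of $g$ has risk $M\{k+\operatorname{mmse}(\bar g)\}$. Hence $B(ML)\le M\{B(L)+k\}$. Since $B$ is nondecreasing,
$$B(x)\le C(1+x),\qquad\limsup_{x\to\infty}\frac{B(x)}x\le\frac{B(L)+k}L\quad\text{for all }L>0.\tag{9}$$
Thus $C_*$ exists, is finite, and satisfies the stated upper bound.

**Step 3: Lower bound from independent blocks of differences.** Put $\underline\rho=\liminf_{x\to\infty}\rho(x)/x$. Fix $L\ge2$, $s\in(0,1)$ and a feasible $g$ on $[0,L]$. Let $U=(g_1,\dots,g_M)$ consist of independent copies of $g$.

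Let $T_0$ and $T_L$ give the Taylor polynomials at the two endpoints, and let $(Aq)(x)=q(x+L)$ for $q\in\mathcal P$. By scaling, the norm of $A$ on $\mathcal P\subset L_2[0,L]$ depends only on $k$. Define
$$q_1=0,\qquad q_{b+1}=A(q_b+T_Lg_b)-T_0g_{b+1}.$$
Let $f$ equal $\sqrt s\,(g_b+q_b)$ on the $b$-th subinterval of $[0,ML]$, after translation.

The derivatives of $f$ of orders $0,\dots,k-1$ match at each junction. So $f^{(k)}$ is the concatenation of the $\sqrt s\,g_b^{(k)}$, and it satisfies the sign constraint if there is one. Since $s<1$, the event $\Omega=\{[f]_p\le1\}$ has probability tending to one as $M\to\infty$. This follows from the law of large numbers if $p<\infty$, and $\Omega$ is certain if $p=\infty$.

An observation of $f$ in unit noise splits into $\sqrt s\,U+\xi$ and the vectors $x_b=\sqrt s\,q_b+\xi_b\in\mathcal P\cong\mathbb R^k$, with independent noises. Because $g_b\perp\mathcal P$, the second inequality in (1) gives, at either endpoint,
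$$\|Tg_b\|\le\|g_b-Tg_b\|\le L^{k+1/2}[g_b]_1 .$$
Hence $E\|x_b-Ax_{b-1}\|\le CL^{k+1/2}$, where $x_0=0$.

A real variable with mean absolute value $a$ has differential entropy at most $\log(2ea)$. By the chain rule, the entropy of $(x_1,\dots,x_M)$ is at most the sum of the entropies of the $x_b-Ax_{b-1}$, and so is at most $CM\log L$. Its entropy given $U$ is that of a standard normal vector, which is positive. Therefore $S=(x_1,\dots,x_M,1_\Omega)$ satisfies
$$\mathcal I(U;S)\le CM\log L .$$

On $\Omega$, we can estimate $\sqrt s\,U$ by projecting a nearly minimax estimator of $f$. On $\Omega^c$, we use the estimate zero, whose loss is $O(M)$ because $g$ has finitely many values. Thus $\operatorname{mmse}_s(U\mid S)\le\rho(ML)/s+o(M)$. Lemma 3(a) with $t=1$ gives
$$M\operatorname{mmse}(g)\le\frac{\rho(ML)}s+o(M)+\frac{CM\log L}{1-s}.$$
By monotonicity, $\liminf_M\rho(ML)/(ML)=\underline\rho$. Divide by $ML$, let $M\to\infty$, and take the supremum over $g$. Choosing $1-s=(\log L/L)^{1/2}$ and using (9), we obtain
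$$B(L)/L\le\underline\rho+C(\log L/L)^{1/2}.\tag{10}$$
In particular, $C_*\le\underline\rho$.

**Step 4: Risk of the posterior mean.** Fix $s\in(0,1)$. All remainders in this step are uniform over $f\in\mathcal F(V)$. By (1) and $n^\beta<2^{j_0+1}$, the average of $|\eta_{I,a}|$ over level $j_0+i$ is at most
$$V2^{(1-i)(k+1/2)}.\tag{11}$$
We bound the three orthogonal parts of $nE\|\hat f-f\|^2$.

The polynomial part contributes $kN=o(n^\beta)$. By Lemma 2 and (11), the fine differences contribute at most
$$C2^{j_0}\sum_{i\ge J}2^i\big(2^{-2i}+iV2^{-3i/2}\big)=o(n^\beta).$$

For the central differences, both $d$ and the bound $N^{-1}\sum_b\|\eta_b\|\le dV2^{(1+J)(k+1/2)}$ are $(\log n)^{o(1)}$, while $\log N\sim\beta\log n$. So Proposition 1 applies. These differences contribute at most $N\operatorname{mmse}(U)+o(n^\beta)$, where $U=\eta_b$ for a uniformly chosen block $b$.

Let $g$ be the restriction of $\sqrt nf$ to that block, with its polynomial part removed and translated to $[0,1/N]$. Its coefficients are $U$ and the fine differences in the block. Let $S$ consist of these fine differences multiplied by $\sqrt s$, each observed with independent standard normal noise.

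With independent noises, the information in $S$ is at most the sum of the informations of the scalar channels. Lemma 3(b), Jensen's inequality and (11) give
$$\mathcal I(U;S)\le C\sum_{i\ge J}2^{J+i}\big(V2^{-3i/2}\big)^{3/4}=o(2^J).$$
Lemma 3(a) then gives
$$\operatorname{mmse}(U)\le\operatorname{mmse}_s(U\mid S)+o(2^J)\le\operatorname{mmse}_s(g)+o(2^J).$$
Since $N2^J\le n^\beta$, we conclude that
$$nE\|\hat f-f\|^2\le N\operatorname{mmse}_s(g)+o(n^\beta).\tag{12}$$

The random function $\sqrt s\,g$ is feasible with radius $\sqrt nV$. By Step 1,
$$\operatorname{mmse}_s(g)\le s^{-1}B\big((nV^2)^\beta/N\big),$$
and the argument of $B$ tends to infinity. Letting $n\to\infty$ and then $s\to1$ gives
$$\limsup_{n\to\infty}\ \sup_{f\in\mathcal F(V)}\frac{nE\|\hat f-f\|^2}{(nV^2)^\beta}\le C_*.\tag{13}$$

**Step 5: Conclusion.** By (8) and (13), $\underline\rho\le C_*$, so $\underline\rho=C_*$. The asymptotic formula and the bounds in Theorem 1 now follow from (8), (9), (10) and (13).

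It remains to prove positivity. Take a nonzero $\varphi\in C_c^\infty(0,1)$ with $|\varphi^{(k)}|\le1/2$, and independent uniform signs $\sigma_i$. The random function
$$\frac{x^k}{2\,k!}+\sum_{i=1}^M\sigma_i\varphi(x-i+1)$$
has its $k$-th derivative in $[0,1]$, so it belongs to every class of radius one on $[0,M]$. Hence $\rho(M)\ge M\operatorname{mmse}(\sigma_1\varphi)$ and $C_*>0$. This completes Theorem 1, and Theorem 2 follows from (13). ∎

### A4 Proof of Theorem 3

Fix $\varepsilon\in(0,1)$. A compact null set carries all but $\varepsilon/2$ of the variation of the singular part of $f^{(k)}$. Cover it by a finite union $D$ of closed dyadic intervals, of total length at most $\varepsilon$. Approximate the absolutely continuous part of $f^{(k)}$ within $\varepsilon/2$ in $L_1$ by a dyadic step function $\nu$. Then $f^{(k)}-\nu$ has variation at most $\varepsilon$ outside $D$.

For large $n$, the interior of each block lies either inside or outside $D$, and $\nu$ is constant on it. Let $g$ be as in (12). Let $S$ record whether the chosen block lies in $D$, together with the value of $\nu$ there. The number of values of $S$ does not grow with $n$, so Lemma 3(a) gives
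$$\operatorname{mmse}_{1/2}(g)\le\operatorname{mmse}_{1/4}(g\mid S)+O(1).$$

Conditionally on the block lying in $D$, the mean of $[g]_1$ is at most $\sqrt nV/|D|$. Outside $D$, subtract from $g$ the function orthogonal to $\mathcal P$ whose $k$-th derivative is $\sqrt n\,\nu$, which is known from $S$. For the remainder, the conditional mean of $[\,\cdot\,]_1$ is at most $\sqrt n\,\varepsilon/(1-|D|)$.

Apply the scaling in Step 1 of Section A3 and the first bound in (9), for the two-sided class with $p=1$. Weighting the two cases by $|D|$ and $1-|D|$ gives
$$\operatorname{mmse}_{1/4}(g\mid S)\le C+C\,\frac{n^\beta}N\big(V^{2\beta}\varepsilon^{1-2\beta}+\varepsilon^{2\beta}\big).$$
By (12) with $s=1/2$,
$$\limsup_{n\to\infty}n^{1-\beta}E\|\hat f-f\|^2\le C\big(V^{2\beta}\varepsilon^{1-2\beta}+\varepsilon^{2\beta}\big).$$
Since $2\beta<1$, the claim follows by letting $\varepsilon\to0$. ∎

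### A5 Proof of Corollary 1

(a) Estimate all differences of level at least $\log_2n$ by zero. By (1), this adds at most $V^2/n$ to the risk.

For the central differences, we use the Fourier kernel method of Zhang (2005). Let $\tilde m$ be the function whose Fourier transform is the empirical characteristic function of $z_1,\dots,z_N$ restricted to $[-\ell,\ell]^d$. Estimate $\eta_b$ by $z_b+\nabla\tilde m(z_b)/\tilde m(z_b)$. Replace the ratio by zero if it is undefined or has norm greater than $\ell$.

At each frequency, the empirical characteristic function differs from that of $m$ by at most $N^{-1/2}$ in mean. Fourier inversion gives
$$E\{\sup|\tilde m-m|+\sup\|\nabla(\tilde m-m)\|\}\le\ell^d(1+\sqrt d\,\ell)N^{-1/2}+Ce^{-\ell^2/4}\le N^{-1/3}.$$
Step 4 of Section A2 now applies with $\tilde m$ in place of $m_b$. The truncation supplies the fourth moment bound and is inactive on $\Omega_b$. Hence Proposition 1 and Theorem 2 hold for this estimator. Since $\tilde m$ is an average of $N$ product sinc kernels, all the required evaluations take $O(N^2d^2)=o(n)$ operations.

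(b) We use the standard splitting argument for aggregation (Nemirovski, 2000). By adding and subtracting suitable multiples of an independent Brownian motion, split $Y$ into independent observations $Y'$ and $Y''$ with precisions $n-n''$ and $n''=\lceil n/\log n\rceil$. From $Y'$, compute the estimators $\hat f_j$ of part (a) for the orders $j\le\log\log n$. Let $\hat\jmath$ minimize $\|\hat f_j\|^2-2\int\hat f_j\,dY''$.

Conditionally on $Y'$, there are standard normal variables $Z_j$ such that, with $Z=\max_j|Z_j|$,
$$\|\hat f_{\hat\jmath}-f\|^2-\|\hat f_k-f\|^2\le2Z\,\|\hat f_{\hat\jmath}-\hat f_k\|/\sqrt{n''}.$$
The triangle inequality gives $\|\hat f_{\hat\jmath}-f\|\le\|\hat f_k-f\|+2Z/\sqrt{n''}$. Since $EZ^2\le\log\log n$, the last term is negligible for each fixed $k$.

(c) Let $f_\theta$ be the step function with values $\theta_i$ on $n$ equal cells. If $\theta$ is in the discrete class, then $f_\theta\in\mathcal F(V)$. From $y$ and independent Brownian bridges, we can construct $Y$ with drift $f_\theta$. Averaging $\hat f$ over the cells does not increase its loss, which proves the upper bound.

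Conversely, the vector $\theta$ of cell averages of any $f\in\mathcal F(V)$ lies in the discrete class, and $\|f-f_\theta\|^2\le V^2/n$. The increments of $Y$ over the cells, multiplied by $n$, form a regression sample with mean $\theta$. By orthogonality, $R_n(V)$ is at most the regression minimax risk plus $V^2/n$. Theorem 1 completes the proof. ∎
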